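\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\ol{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gl}{Glue}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[First Betti numbers and Picard groups of strata]{First Betti numbers and Picard groups of strata of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
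We prove that every connected component of every projectivized stratum of holomorphic abelian differentials has first Betti number zero. Its Picard group is therefore finitely generated, and line bundles on it are determined by their first Chern classes. The main step is to show that the multi-scale compactification has trivial Albanese variety. We also show that these conclusions fail for a natural finite cover of a stratum in genus four.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\geq 2$ and a partition $\mu=(m_1,\ldots,m_n)$ of $2g-2$. The \emph{stratum} $\cH(\mu)$ is the moduli space of smooth complex curves of genus $g$ with distinct points $z_1,\ldots,z_n$ and a differential whose divisor is $\sum m_iz_i$. Its projectivization is $\cP(\mu)=\cH(\mu)/\CC^*$. We regard both as quasiprojective orbifolds, that is, as smooth Deligne--Mumford stacks.

Kontsevich--Zorich \cite{KZ} determined the connected components of all strata. Much less is known about their higher Betti numbers and their fundamental groups; see the survey \cite{CY}. The hyperelliptic components are described by braid groups, and there are explicit results in low genus, for example \cite{LM,DL,Gi}. For strata with many simple zeros, Salter \cite{Sal} determined the fundamental group, and Chen--Larson \cite{CL} and Tosteson \cite{To} computed the rational cohomology in a range of degrees. The cohomological results require roughly $g$ simple zeros or more, and Tosteson asks what happens outside this range. Calderon--Salter \cite{CS} found the image of the fundamental group in the mapping class group for all nonhyperelliptic components with $g\geq5$. This does not bound the first Betti number from above, since the kernel is unknown in general.

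In this paper we compute the first Betti number of $\cP(\mu)$ with no restriction on the genus, the partition or the component.

\subsection{The first Betti number}

\begin{theorem}\label{main}
Let $X$ be a connected component of $\cP(\mu)$. Then $H^1(X,\QQ)=0$. Equivalently, the orbifold fundamental group of $X$ has finite abelianization.
\end{theorem}

Let $\ol X$ be the multi-scale compactification of $X$ constructed in \cite{BCGGM}. The mixed Hodge structure on $H^1(X,\QQ)$ has weights $1$ and $2$, which correspond to the two parts of the following result.

\begin{theorem}\label{compact}
Let $X$ be a connected component of $\cP(\mu)$.
\begin{enumerate}
\item Every morphism from $\ol X$ to an abelian variety is constant, and $H^1(\ol X,\QQ)=0$.
\item Every invertible regular function on $X$ is constant, and the irreducible boundary divisors are linearly independent in $H^2(\ol X,\QQ)$.
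\end{enumerate}
\end{theorem}

\subsection{Picard groups}
The use of first homology to control the Picard group of a moduli space goes back to Mumford \cite{Mu}. It was developed by Hain \cite{Hain} for curves with level structure, and by Kordek \cite{Ko} for orbifold moduli spaces of curves with symmetry. The same technique gives the following.

\begin{theorem}\label{picard}
Let $X$ be a connected component of $\cP(\mu)$. Then $\Pic X$ is finitely generated, the first Chern class $\Pic X\to H^2(X,\ZZ)$ is injective, and the torsion subgroup of $\Pic X$ is $\Hom(\pi_1^{\mathrm{orb}}(X),\CC^*)$.
\end{theorem}

Theorems \ref{main} and \ref{picard} also hold when the zeros are not labelled. Rational Picard groups were computed in \cite{To} for strata with many simple zeros. In general they are not spanned by tautological classes \cite{Ch2}.

Let $\eta$ be the tautological line bundle $\cO(-1)$ on $X$.

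\begin{corollary}\label{unproj}
Let $\cH$ be the component of $\cH(\mu)$ over $X$. Then $\Pic\cH$ is finitely generated. The first Betti number of $\cH$ is $1$ if $\eta$ is torsion in $\Pic X$, and is $0$ otherwise.
\end{corollary}

\subsection{Finite covers}
As in the work of Arbarello--Cornalba \cite{AC} and Gibney--Keel--Morrison \cite{GKM} on $\ol\cM_{g,n}$, we restrict to smaller and smaller boundary strata. A direct induction is impossible, because boundary strata of $\ol X$ can have nontrivial Albanese varieties. One reason is that modular curves occur as strata of meromorphic differentials. Another is that the pieces of a degenerate differential are glued using \emph{prongs}, that is, horizontal directions at zeros and poles. Marking prongs can create holomorphic $1$-forms even on a holomorphic stratum.

\begin{proposition}\label{example}
The finite cover of $\cH(2,2,2)^{\mathrm{even}}$ obtained by marking a prong at each zero has a dominant rational map to the Fermat cubic curve. Its Picard group is not finitely generated.
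\end{proposition}

We therefore study each boundary curve together with the rest of the degenerate surface. Boissy's theorem on prongs \cite{Bo2} restricts the curves on which a map to an abelian variety can be nonconstant. We place each remaining curve in a two-dimensional boundary stratum and show there that it is contracted.

\subsection{Outline}
Section \ref{prelim} collects the results that we quote, and Section \ref{prongs} describes the monodromy of prongs. In Section \ref{maps} we consider strata with two simple poles and reduce to two kinds of boundary curves. These are treated in Sections \ref{spheres} and \ref{tori}. In Section \ref{holo} we return to holomorphic strata and prove the results stated above.

\section{Preliminaries}\label{prelim}

\subsection{Strata and their components}
From now on the entries of $\mu$ may be arbitrary integers. A \emph{zero} is a marked point of order at least $0$, and a \emph{positive zero} is one of order at least $1$. The dimension of $\cP(\mu)$ is $2g+n-2$ if there are no poles, and $2g+n-3$ otherwise.

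In positive genus, forgetting points of order $0$ does not affect the set of components. A component is \emph{hyperelliptic} if, after these points are forgotten, all its differentials are anti-invariant under a hyperelliptic involution. Such a component has one positive zero or two of equal order. It has at most two poles, and if there are two then they have equal order.

\begin{theorem}[Kontsevich--Zorich \cite{KZ}, Boissy \cite{Bo1,Bo2}]\label{components}
Let $\nu$ be a partition of $2g-2$, with $g\geq2$. With unlabelled points, the genus $g$ stratum $\cH(\nu)$ and the genus $g-1$ stratum $\cH(\nu,-1,-1)$ have the same number of components. For $g\geq4$, each has two nonhyperelliptic components, distinguished by spin parity, if all entries of $\nu$ are even, and has one otherwise. The nonhyperelliptic components of $\cH(\nu,-1,-1)$ remain connected when the points are labelled.
\end{theorem}

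\subsection{Multi-scale differentials}
By \cite{BCGGM}, $\cP(\mu)$ is the complement of a normal crossing divisor in a smooth proper Deligne--Mumford stack $\ol\cP(\mu)$. Its coarse space is projective \cite{CCM}.

A point of $\ol\cP(\mu)$ is represented by a stable pointed curve, a division of the vertices of its dual graph into ordered \emph{levels}, and a nonzero meromorphic differential on each component. The orders at the marked points, or \emph{legs}, are given by $\mu$. A \emph{horizontal} edge lies within one level, and corresponds to two simple poles with opposite residues. Any other edge has a zero of order $\kappa-1\geq0$ at its upper end and a pole of order $-\kappa-1$ at its lower end, and it carries one of $\kappa$ possible \emph{prong-matchings}. These data are taken up to rescaling each level.

The residues must satisfy the \emph{global residue condition}. For each level, it imposes one linear equation for each connected component of the graph above that level which contains no marked pole.

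For such a level graph $\Gamma$, let $D_\Gamma^\circ$ be the corresponding locus and $D_\Gamma$ its closure. If $\Gamma'$ is obtained by merging consecutive levels of $\Gamma$ and contracting the edges between them, then $D_\Gamma\subset D_{\Gamma'}$. A boundary divisor is either \emph{horizontal}, with one level and one edge, or \emph{vertical}, with two levels and no horizontal edges.

Suppose that $\Gamma$ has no horizontal edges. The differentials on its $i$th level form a projectivized stratum $B_i$, possibly with disconnected curves and residue conditions. This has a smooth multi-scale compactification $\ol B_i$. Put $\ol B_\Gamma=\prod\ol B_i$.

\begin{theorem}[Costantini--M\"oller--Zachhuber {\cite[Section 4]{CMZ}}]\label{clutch}
There are a proper stack $D^s_\Gamma$ of pure dimension and finite surjective morphisms
$$D_\Gamma\xleftarrow{\ c\ }D^s_\Gamma\xrightarrow{\ p\ }\ol B_\Gamma,$$
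where $p$ records the restrictions of a multi-scale differential to the levels of $\Gamma$.
\end{theorem}

For $Z\subset\ol B_\Gamma$ we write $\Gl(Z)=c(p^{-1}(Z))$. This is the set of multi-scale differentials obtained by gluing the entries of a point of $Z$ along $\Gamma$, with all possible prong-matchings.

\subsection{Complete subvarieties}
The argument for the next lemma is Chen's proof that meromorphic strata contain no complete curves \cite{Ch1}, with the boundary terms retained.

\begin{lemma}\label{psi}
Suppose that $\mu$ has a pole $q$. Every irreducible complete curve in $\ol\cP(\mu)$ that meets $\cP(\mu)$ also meets a vertical divisor in which $q$ is on the upper level.
\end{lemma}

\begin{proof}
For each marked point $i$ we have $c_1(\eta)=(m_i+1)\psi_i-\sum\ell_\Delta D_\Delta$, where $\ell_\Delta>0$ and the sum is over the vertical divisors with $i$ on the lower level; see \cite{Sau} and \cite[Proposition 8.2]{CMZ}. Choose a zero $z$. Subtracting two of these relations gives
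$$(m_z+1)\psi_z-(m_q+1)\psi_q=\sum_{z\text{ lower},\ q\text{ upper}}\ell_\Delta D_\Delta-\sum_{q\text{ lower},\ z\text{ upper}}\ell_\Delta D_\Delta .$$
A $\psi$ class has positive degree on every irreducible complete curve meeting $\cM_{g,n}$. For $n=1$ this is Arakelov's theorem, and it follows in general by forgetting points; see \cite[Chapter XIV]{ACG}. So the left side has positive degree on our curve, which must meet a divisor in the first sum.
\end{proof}

\begin{lemma}\label{diaz}
For $g,n\geq1$, complete subvarieties of $\cM_{g,n}$ have dimension at most $g-1$.
\end{lemma}

\begin{proof}
The morphism $\cM_{g,n}\to\cM_{g,1}$ has affine fibers, so we may take $n=1$. The case $g=1$ is clear. For $g\geq2$, Diaz \cite{Di} proved the bound $g-2$ for $\cM_g$.
\end{proof}

\section{The monodromy of prongs}\label{prongs}

In this section $Y$ is a connected component of a meromorphic stratum $\cH(\mu)$. We assume either that no pole is simple, or that the only poles are two simple ones.

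Put $\kappa_i=m_i+1$, and let $L_i$ be the cotangent line at $z_i$. The leading coefficient of the differential at $z_i$ is a nonzero element $\lambda_i\in L_i^{\otimes\kappa_i}$. If $\kappa_i\neq0$, a \emph{prong} at $z_i$ is a vector $v_i\in L_i$ with $v_i^{\otimes\kappa_i}=\lambda_i$. Prongs correspond to horizontal separatrices. Marking a prong at every such point gives a cover $Y^{\mathrm{pr}}\to Y$ with group $\prod\ZZ/\kappa_i$. Its $i$th generator multiplies $v_i$ by $\exp(2\pi\sqrt{-1}/\kappa_i)$.

We write a character of this group as a tuple
$$x=(x_i),\qquad x_i\in\QQ/\ZZ,\qquad\kappa_ix_i=0,$$
with $x_i=0$ at simple poles. It defines a rank one local system $\chi_x$ on $Y$. Where the $L_i$ are trivialized, $\chi_x$ has the monodromy of $\prod\lambda_i^{x_i}$. We call $x$ a \emph{relation} if $\chi_x$ is trivial. We write $W_1H^1(Y,\chi_x)$ for the corresponding summand of $W_1H^1(Y^{\mathrm{pr}},\CC)$, the first cohomology of a smooth compactification of $Y^{\mathrm{pr}}$. Finally, set
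$$c_{ij}(x)=m_jx_i+m_ix_j\qquad(i\neq j),$$
and let $\varepsilon$ be the character with $\varepsilon_i=m_i/2$ whenever $m_i\neq-1$.

\begin{theorem}[Boissy \cite{Bo2}]\label{boissy}
If $Y$ has positive genus and is not hyperelliptic, then $Y^{\mathrm{pr}}$ has at most two connected components.
\end{theorem}

\begin{lemma}\label{relations}
The following statements hold.
\begin{enumerate}
\item If $x$ is a relation, or if $H^1(Y,\chi_x)\neq0$, then $\sum x_i=0$.
\item The character $\varepsilon$ is a relation. If $Y$ has positive genus and is not hyperelliptic, then every relation is $0$ or $\varepsilon$.
\item If a relation $x$ is supported on the zeros, then $c_{ij}(x)=0$ for any two zeros. The same holds with poles in place of zeros.
\item If $Y$ has genus $0$ and four marked points, and $W_1H^1(Y,\chi_x)\neq0$, then all $c_{ij}(x)$ are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
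(1) The monodromy of $\chi_x$ along a fiber of the $\CC^*$-bundle $Y\to Y/\CC^*$ is $\exp(2\pi\sqrt{-1}\sum x_i)$. If it is nontrivial, all cohomology of $\chi_x$ vanishes.

(2) The first assertion is an algebraic form of Boissy's invariant. The bundle $\theta=\cO(\sum\lceil m_i/2\rceil z_i)$ satisfies $\theta^{2}\cong K(\sum_{m_i\text{ odd}}z_i)$. At a point of odd order $m_i\neq-1$, the vector $e_i=v_i^{-\kappa_i/2}\in\theta|_{z_i}$ has square with residue $1$. Group these points in pairs, glue the two points of each pair, and glue $\theta$ by $e_i\mapsto\sqrt{-1}\,e_j$. If there are two simple poles, glue them too, using the section $1$ of $\theta$.

We obtain a theta characteristic on a nodal curve. Its parity is locally constant in families, and changes when one gluing is multiplied by $-1$ \cite{Harris}. The $i$th generator of the deck group changes the sign of $e_i$. So the monodromy of $Y^{\mathrm{pr}}$ lies in the kernel of $\varepsilon$.

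For the second assertion, Theorem \ref{boissy} says that the group of relations has order at most $2$. If $\varepsilon=0$, all nonzero $\kappa_i$ are odd, so this group has odd order.

(3) In genus $0$, write the differential as $t\prod(z-z_i)^{m_i}dz$. Then
\begin{equation}\label{genuszero}
\prod\lambda_i^{x_i}=\text{const}\cdot t^{\sum x_i}\prod_{i<j}(z_i-z_j)^{c_{ij}(x)},
\end{equation}
so all $c_{ij}$ of a relation vanish. In the nonhyperelliptic case of positive genus, use (2). In the hyperelliptic case, either $x=0$ or $x$ takes opposite values at two points of equal order. Any other zero has order $0$, and there is no third pole, so the assertion follows.

(4) By (1), $\chi_x$ descends to $\cM_{0,4}$. The associated cyclic cover has positive genus, so it is ramified over all three punctures. By \eqref{genuszero}, the local monodromies are given by the $c_{ij}(x)$.
\end{proof}

We call a component of $\cH(\nu,-1,-1)$ \emph{twin} if it is hyperelliptic with two positive zeros. Both then have order equal to the genus. By Lemma \ref{relations}(1) and (2),
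\begin{equation}\label{nontwin}
\text{on a component of $\cH(\nu,-1,-1)$ that is not twin, every relation is $0$ or $\varepsilon$.}
\end{equation}
This includes genus $0$, where all zeros have order $0$.

\section{Maps to abelian varieties}\label{maps}

This section and the next two are devoted to the following result.

\begin{proposition}\label{twopoles}
Let $\nu$ be a partition of $2g-2$. Every morphism from $\ol\cP(\nu,-1,-1)$ to an abelian variety has finite image.
\end{proposition}

\subsection{Contracted subvarieties}
Let $\alpha:\ol\cP(\mu)\to A$ be a morphism to an abelian variety, where for now $\mu$ is arbitrary. Let $\Gamma$ have no horizontal edges. We say that $Z\subset\ol B_\Gamma$ is \emph{contracted} if $\alpha(\Gl(Z))$ is finite.

\begin{lemma}\label{nef}
Let $S$ be a component of $\ol B_i$, and let $y\in\prod_{j\neq i}\ol B_j$.
\begin{enumerate}
\item For closed $Z\subset S$, whether $Z\times\{y\}$ is contracted depends only on the connected component containing $y$.
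\item If $(S\cap B_i)\times\{y\}$ is contracted, then so is $S\times\{y\}$.
\item Suppose that $S$ is a surface and $f$ is a nonconstant rational function on it. If the polar divisor of $f$ in $S\times\{y\}$ is contracted, then so is its zero divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be a general member of a very ample linear system on $A$, and put $H=p_*(\alpha c)^*\Theta$. This is an effective $\QQ$-divisor, supported on the points $b$ for which $\alpha(\Gl(b))$ meets $\Theta$. A given irreducible curve is not contained in $H$, and it meets $H$ exactly when it is not contracted. So the class of $H$ is nef, and its degree on a curve is zero exactly when that curve is contracted.

A closed subset is contracted if and only if all curves in it are. Part (1) follows because degrees are constant in families. Part (2) follows because a nef class of degree zero on a general complete intersection curve is numerically trivial. Part (3) follows because the zero and polar divisors have the same $H$-degree.
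\end{proof}

\begin{lemma}\label{scaling}
Let $I$ be a nonempty proper subset of the vertices on one level of $\Gamma$. Suppose that the vertices in $I$ have no poles, or that $\Gamma$ imposes no residue conditions. Then $\alpha$ is constant on the curves in $D^\circ_\Gamma$ obtained by rescaling the differentials on $I$. If $\Gamma'$ is obtained by moving $I$ to a new level immediately below, then $\alpha(D_\Gamma)\subset\alpha(D_{\Gamma'})$.
\end{lemma}

\begin{proof}
Let $N$ be a positive common multiple of the integers $\kappa$ of the edges. Multiply the differentials on $I$ by $t^N$, and the prong-matchings by the corresponding integral powers of $t$. The residue conditions are preserved, so we get a morphism $\CC^*\to D_\Gamma^\circ$. Its composition with $\alpha$ is constant, since $A$ contains no rational curves. Its limit at $t=0$ lies in $D_{\Gamma'}$.
\end{proof}

\subsection{Reduction to boundary curves}
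Until the end of Section \ref{tori} we take $\mu=(\nu,-1,-1)$.

A level graph is \emph{rooted} if it has no horizontal edges, both simple poles lie on one vertex, called the \emph{root}, and every other vertex has a pole. Every vertex is then joined to the root by an ascending path. Hence a rooted graph imposes no residue conditions. A \emph{tower} is a rooted graph with one vertex on each level.

\begin{lemma}\label{tower}
If $\alpha$ has infinite image, there is a tower $\Gamma$ such that $\dim D_\Gamma=1$ and $\alpha(D_\Gamma)$ is infinite.
\end{lemma}

\begin{proof}
The graph with no edges is a tower. Among the towers with $\alpha(D_\Gamma)$ infinite, choose one with the most levels.

Let $\Delta$ be obtained by replacing a vertex $v$ of $\Gamma$ with the graph of a vertical divisor in which some pole of $v$ is on the upper level. We claim that $\alpha(D_\Delta)$ is finite. On the upper of the two new levels, move down the vertices without poles, if there are any, and merge them into the lower new level. The resulting graph is rooted. Indeed, if $v$ is the root, the residue theorem puts both simple poles on one upper vertex. This graph has more levels than $\Gamma$. Now separate the vertices on each of its levels to obtain a tower $\Gamma'$. Lemma \ref{scaling} gives $\alpha(D_\Delta)\subset\alpha(D_{\Gamma'})$, and the latter is finite by the choice of $\Gamma$.

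Let $F$ be the finite union of the sets $\alpha(D_\Delta)$, and suppose that $\dim D_\Gamma\geq2$. Choose a general point $s$ of a component of $D_\Gamma^s$ on which $\alpha c$ is nonconstant. Choose an ample divisor in $A$ that contains $\alpha c(s)$ and misses $F$. Its preimage contains an irreducible complete curve through $s$. This curve projects to a curve in some $\ol B_i$ that meets $B_i$. By Lemma \ref{psi}, its image under $c$ meets one of the $D_\Delta$, a contradiction.
\end{proof}

In such a tower exactly one level has dimension $1$. Its vertex is a sphere with four special points or a torus with two.

\subsection{Configurations}
A \emph{configuration} $(U,P)$ is a rooted graph with root $U$, a single vertex $P$ on the second level, and at most one further level, together with a component $Y_v$ of the unprojectivized stratum at each vertex $v$. We call the third level the \emph{bottom}. It may have several vertices, and there may be edges from $U$ to the bottom. We apply words such as ``twin'' to a vertex $v$ when they apply to $Y_v$, and we write $\ol U$ and $\ol P$ for the compactifications of $Y_U/\CC^*$ and $Y_P/\CC^*$.

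The configuration is \emph{null} if $\ol P\times\{y\}$ is contracted for $y$ in the chosen components of the other levels. By Lemma \ref{nef}(1) this does not depend on $y$, which may be a boundary point.

Suppose that a vertex $P$ other than the root is alone on its level in a rooted graph. Merge all levels above $P$ into one, and all levels below $P$ into another. For any $y$, the set $\Gl(\ol P\times\{y\})$ is a finite union of the corresponding sets for configurations on the merged graph. So $\ol P\times\{y\}$ is contracted if all these configurations are null. We refer to this as \emph{merging}.

\begin{lemma}\label{criterion}
If a configuration $(U,P)$ is not null, there are characters $x_v$ at its vertices with the following properties:
\begin{enumerate}
\item they vanish on the legs and take opposite values at the two ends of each edge;
\item $x_v$ is a relation on $Y_v$ for every $v\neq P$;
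\item $W_1H^1(Y_P,\chi_{x_P})\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T\to\prod Y_v$ be the cover given by choosing a prong-matching at each edge. Gluing defines a morphism $T\to\ol\cP(\mu)$. Up to a fixed constant, a prong-matching is the tensor product of prongs at the two ends of the edge. The integers $\kappa_i$ at these ends are opposite. So $T$ is a quotient of $\prod Y_v^{\mathrm{pr}}$, and the characters of its deck group are those satisfying (1).

Let $T'$ be the preimage in $T$ of $Y_P$ times a point. By Lemma \ref{nef}(2), $\alpha$ is nonconstant on a component of $T'$. Hence some class pulled back from $H^1(A,\CC)$ to $W_1H^1(T,\CC)$ is nonzero on $T'$. The same is true of one of its isotypic parts, which lies in
$$H^1\Big(\prod Y_v,\ \boxtimes\chi_{x_v}\Big)=\bigoplus_v\Big(H^1(Y_v,\chi_{x_v})\otimes\bigotimes_{w\neq v}H^0(Y_w,\chi_{x_w})\Big).$$
Only the summand with $v=P$ can restrict nontrivially to $T'$. This gives (2). Since the deck group and the restriction map preserve $W_1$, we also get (3).
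\end{proof}

\subsection{Enlarging a configuration}
We will split a three-pointed sphere off the root and merge it with $P$. The required degenerations come from the handle-bubbling and zero-merging constructions of \cite{KZ,Bo1}.

\begin{lemma}\label{degenerate}
Suppose that $U$ has genus $h$, and let $u$ be a zero of $U$ of order $M$. In each of the following cases, $\ol U$ has a boundary point with two vertices: a root $U'$ and, below it, a three-pointed sphere $R$ containing $u$.
\begin{enumerate}
\item $U$ is not hyperelliptic and $h\geq4$. The orders on $R$ are $(M,-a,-b)$, for any prescribed distinct $a,b\geq2$ with $a+b=M+2$.
\item $U$ is hyperelliptic and $M=2h\geq4$. The orders on $R$ are $(2h,-h-1,-h-1)$.
\item $U$ is twin and $M=h$. The orders on $R$ are $(h,h,-2h-2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Form a tower with three vertices. The root has genus $h-1$ and the orders of $U$, with $M$ replaced by $M-2$. At that zero attach a sphere with orders $(-M,a-2,b-2)$, and to this sphere attach $R$ by two edges. There are no residue conditions, so we obtain a boundary point of some component of the stratum of $U$.

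This component is not hyperelliptic. Otherwise the hyperelliptic involution would extend to the limit, after forgetting points of order $0$. It would act by $-1$ on the first homology of the dual graph, so it would exchange the two parallel edges and force $a=b$.

The upper edge is separating. So if all zeros have even order, the spin parity is the sum of the parity of the root and a term depending only on the two lower levels. By Theorem \ref{components} the root can have either parity, and we can arrange that the component is $Y_U$. Now merge the two upper levels.

(2) and (3) The differentials are multiples of $z^h\,dz/w$ on the curves
$$w^2=z\prod_{i=1}^{2h+1}(z-e_i)\qquad\text{and}\qquad w^2=\prod_{i=1}^{2h+2}(z-e_i),$$
respectively. Let $e_1\to0$, keeping the points of order $0$ in general position.
\end{proof}

Suppose that $u$ is attached to $P$, and that no other point of $R$ is. Merging $R$ and $P$ gives a vertex $Q$ and configurations $(U',Q)$. The gluings of $R$ to points of $\ol P$ form a boundary divisor $E$ in the compactified stratum of $Q$. We may test whether $(U,P)$ is null at the boundary point of $\ol U$ given by Lemma \ref{degenerate}. Therefore
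\begin{equation}\label{enlarge}
(U,P)\text{ is null if $E$ is contracted.}
\end{equation}
Here and below the other levels are held fixed and omitted from the notation.

\section{Spheres with four special points}\label{spheres}

\begin{proposition}\label{sphereprop}
Every configuration $(U,P)$ in which $P$ is a four-pointed sphere is null.
\end{proposition}

We number the points of $P$ by $1,\ldots,4$ and write $m_1,\ldots,m_4$ for their orders. If the configuration is not null, we choose characters as in Lemma \ref{criterion} and write $x_P=(x_1,\ldots,x_4)$ and $c_{ij}=c_{ij}(x_P)$. By Lemma \ref{relations},
\begin{equation}\label{nonzero}
x_1+x_2+x_3+x_4=0,\qquad c_{ij}\neq0\quad\text{for all }i\neq j.
\end{equation}
The relation on $U$ is supported on zeros, and those on the bottom are supported on poles. So if $i$ and $j$ are attached to the same vertex, Lemma \ref{relations}(3) at that vertex gives
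\begin{equation}\label{same}
(m_j+2)x_i+(m_i+2)x_j=0,\qquad\text{that is,}\qquad c_{ij}=-2(x_i+x_j).
\end{equation}

\subsection{Five points on a line}
Suppose that we enlarge the configuration along the pole $4$. Then $Q$ is a sphere with points $1,2,3,s,t$, where $s$ and $t$ come from $R$. Let $D_{ij}\subset\ol Q$ be the boundary divisor with one edge that separates $i,j$ from the other three points. Thus $E=D_{st}$.

\begin{lemma}\label{keel}
If $D_{1s}$ and $D_{2t}$ are contracted, then $(U,P)$ is null.
\end{lemma}

\begin{proof}
The cross-ratio
$$\frac{(z_s-z_t)(z_1-z_2)}{(z_1-z_s)(z_2-z_t)}$$
vanishes on $E$. Its polar divisor consists of $D_{1s}$, $D_{2t}$, and possibly vertical divisors with two edges. A divisor of the last kind has three three-pointed spheres, two of them on one level, so it is contracted by Lemma \ref{scaling}. Apply Lemma \ref{nef}(3) and \eqref{enlarge}.
\end{proof}

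\subsection{Roots that are not twin}

\begin{lemma}\label{stepone}
Proposition \ref{sphereprop} holds if $U$ is not twin.
\end{lemma}

\begin{proof}
Suppose that the configuration is not null. By \eqref{nontwin}, the characters are $2$-torsion on every edge at $U$. If $P$ has two poles $i$ and $j$, both are attached to $U$, and \eqref{same} gives $c_{ij}=0$. This proves the lemma whenever $P$ has at least two poles.

We may now assume that $4$ is the only pole. It is attached to a zero $u$ of order $M=m_1+m_2+m_3$, and $2x_4=0$. We have
$$c_{12}+c_{13}+c_{14}=-2(m_1+1)x_1=0.$$
Three nonzero $2$-torsion elements of $\QQ/\ZZ$ cannot have sum zero, so some $2x_i$ is nonzero. The point $i$ is then attached to a bottom vertex $V$.

The values of $2x_V$ have sum zero, and the edges from $U$ contribute nothing to this sum. So a second point of $P$ is attached to $V$. Say that $1$ and $2$ are attached to $V$. By \eqref{same},
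$$2x_3=-2(x_1+x_2)=c_{12}\neq0.$$
The same sum now shows that $3$ is attached to $V$ as well. By symmetry, $2x_1$ and $2x_2$ are nonzero too. Since $(m_i+1)x_i=0$, we get $m_1,m_2,m_3\geq2$.

We claim that these three orders are distinct. Suppose that $m_1=m_2$. Choose a prime $\ell$ such that $2x_3$ has nonzero $\ell$-primary part, and let $\xi_i$ be the $\ell$-primary part of $x_i$. Then $\ell$ divides $m_3+1$, so $m_3+2$ is prime to $\ell$. Equation \eqref{same} for the pairs $\{1,3\}$ and $\{2,3\}$ gives $\xi_1=\xi_2$. For the pair $\{1,2\}$ it then gives $0=2(m_1+2)\xi_1=2\xi_1$. Hence $2\xi_3=-2\xi_1-2\xi_2=0$, a contradiction.

Renumber so that $2\leq m_1<m_2<m_3$. Then $M\geq9$, so $U$ has genus $h\geq5$. We enlarge the configuration using Lemma \ref{degenerate}(1) or (2), with poles $s,t$ of orders $-a,-b$. If $U$ is not hyperelliptic, take $a=m_1+3$ and $b=m_2+m_3-1>a$. If $U$ is hyperelliptic, then $a=b=h+1$, and $2h=M\geq2m_2+3$. In both cases
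$$a\geq m_1+3,\qquad b\geq m_2+3.$$

On $D_{1s}$, the sphere containing $1$ and $s$ has a zero of order $a-m_1-2\geq1$ at the node. So it lies above the four-pointed sphere, which has poles at $t$ and at the node. After merging, the root has three positive zeros of orders $m_1$, $a-m_1-2$ and $b-2$, and so is not twin. By the first paragraph, $D_{1s}$ is contracted. The same argument applies to $D_{2t}$. Lemma \ref{keel} now shows that $(U,P)$ is null.
\end{proof}

\subsection{Twin roots}

\begin{proof}[Proof of Proposition \ref{sphereprop}]
By Lemma \ref{stepone} we may assume that $U$ is twin, with positive zeros $u$ and $s$ of order $h\geq1$. Suppose that the configuration is not null. The character $x_U$ takes opposite values at $u$ and $s$. So by \eqref{nonzero} and \eqref{same}, these points are not both attached to $P$.

A pole of $P$ attached to any other point of $U$ has order $-2$, and $x_P$ vanishes there. By \eqref{nonzero} there is at most one such pole. It cannot be the only pole, since the other three orders would then be $0$ and we would have $x_P=0$.

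We may therefore assume that $4$ is attached to $u$, that $1$ and $2$ are zeros with $m_2\leq m_1$, and that $3$ is a zero or a pole of order $-2$. We have $m_1+m_2+m_3=h$.

Suppose first that $m_2<h$. Enlarge the configuration using Lemma \ref{degenerate}(3), so that $t$ has order $-2h-2$. On $D_{1s}$ the four-pointed sphere lies directly below $U'$, which has only one positive zero. On $D_{2t}$ the three-pointed sphere is the upper one, and has a zero of order $2h-m_2$ at the node. After merging, the root has zeros of the distinct orders $m_2$ and $2h-m_2$, and its other zeros have order $0$. Neither root is twin. By Lemmas \ref{stepone} and \ref{keel}, the configuration is null.

Now suppose that $m_2\geq h$. This forces $m_3=-2$ and $h\leq2$. Then $x_3=0$, and $c_{i3}=-2x_i\neq0$ for $i=1,2,4$. Since $(h+1)x_4=0$, we must have $h=2$. The orders on $P$ are then $(2,2,-2,-4)$.

The elements $x_1,x_2,x_4$ have order $3$ and sum zero, so they have a common value $\xi$. The value of $x_U$ at $s$ is also $\xi$. Thus $1$, $2$ and $s$ are attached to the bottom. All other edges to the bottom start at points of order $0$ and carry the value $0$. The values at each bottom vertex have sum zero, so $1$, $2$ and $s$ are attached to the same vertex. But \eqref{same} for the pair $\{1,2\}$ now reads $8\xi=0$, a contradiction.
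\end{proof}

\section{Tori with two special points}\label{tori}

We first recall the small strata in genus one. A component of $\cP(n,-n)$ is a modular curve $Y_1(k)$, where $k\mid n$ is the order of the difference of the two points. It has genus zero for $k\leq10$.

For three points of nonzero orders $m_1,m_2,m_3$, put $d=\gcd(m_1,m_2,m_3)$. The class $\tau$ of $\sum(m_i/d)z_i$ has order $k$ for some $k\mid d$. Take $z_1$ as origin and apply an element of $\mathrm{GL}_2(\ZZ)$ to $(z_2,z_3)$ so that one coordinate becomes $\tau$. This identifies each component of the projectivized stratum with an open subset of the universal elliptic curve over $Y_1(k)$. The monodromy has no invariants in the first cohomology of the fiber. Hence
\begin{equation}\label{smalllevel}
W_1H^1(\cH(m_1,m_2,m_3),\CC)=0\qquad\text{if }d\leq3.
\end{equation}

\begin{proposition}\label{torusprop}
Every configuration $(U,P)$ in which $P$ is a two-pointed torus is null.
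\end{proposition}

\begin{proof}
Suppose not, and choose a counterexample in which $P$ has orders $(n,-n)$ with $n$ minimal. The two entries of the character $x_P$ from Lemma \ref{criterion} are opposite, so they are killed by both $n+1$ and $n-1$. Thus $x_P$ is $0$ or $\varepsilon$, and $\chi_{x_P}$ is trivial. It follows that $Y_P/\CC^*=Y_1(k)$ has positive genus, and $n\geq k\geq11$. The pole of $P$ is attached to a zero of order $n-2\geq9$, so $U$ has genus $h\geq5$.

\smallskip
\emph{Case 1: $U$ is not hyperelliptic.} Use Lemma \ref{degenerate}(1) with $(a,b)=(3,n-3)$. Then $Q$ is a torus with orders $(n,-3,3-n)$. The root $U'$ has positive zeros of the distinct orders $1$ and $n-5$, so it is not twin.

If some configuration $(U',Q)$ is not null, apply Lemma \ref{criterion} to it. By \eqref{nontwin}, $x_{U'}=\delta\varepsilon$ with $\delta\in\{0,1\}$. The orders at the two ends of an edge have the same parity, so $x_Q$ agrees with $\delta\varepsilon$ at both poles. Both characters have sum zero, so $x_Q=\delta\varepsilon$ and $\chi_{x_Q}$ is trivial. This contradicts \eqref{smalllevel}. Hence $E$ is contracted, and $(U,P)$ is null by \eqref{enlarge}.

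\smallskip
\emph{Case 2: $U$ is twin.} Here $n=h+2$. Lemma \ref{degenerate}(3) gives a torus $Q$ with orders $(h+2,h,-2h-2)$. The root $U'$ has only one positive zero, so its only relation is $0$. If some $(U',Q)$ is not null, then $x_Q$ vanishes at the pole. Its other two entries are opposite and are killed by $h+3$ and $h+1$. Thus $x_Q$ is $0$ or $\varepsilon$, and we conclude as in Case 1.

\smallskip
\emph{Case 3: $U$ is hyperelliptic with one positive zero.} Here $n=2a$, where $a=h+1$. Lemma \ref{degenerate}(2) gives a torus $Q$ with a zero $z$ of order $2a$ and poles $q_1,q_2$ of order $-a$. Along $E$ the two poles collide at a point $q$, and $q-z$ has order $k\geq11$. Fix a component $\ol Q$ that meets $E$. The torsion class $q_1+q_2-2z$ has limit $2(q-z)\neq0$, so it is nonzero on this component.

Choose a nonzero holomorphic differential $\omega_0$ on the torus, and let $w_i$ be the coordinate centered at $q_i$ with $dw_i=\omega_0$. Write our differential as $(\lambda_iw_i^{-a}+\cdots)\omega_0$ near $q_i$. The ratio
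$$f=\lambda_1/\lambda_2$$
is unchanged by rescaling either differential. So it is an invertible function on $Y_Q/\CC^*$. On a fixed torus, $f$ tends to $0$ when $q_1$ approaches $z$, because $q_2$ then stays away from $z$. It tends to $(-1)^a$ when $q_1$ and $q_2$ collide. Thus $f$ is nonconstant, and $f-(-1)^a$ vanishes along $E\cap\ol Q$.

We check that every boundary divisor along which $f$ has a pole is contracted.
\begin{itemize}
\item On a horizontal divisor the general curve is irreducible, since no subset of $\{z,q_1,q_2\}$ has total order $-1$. Taking $\omega_0$ to generate the dualizing sheaf shows that $f$ is regular there.
\item On a vertical divisor with a vertex of genus one, some of the points have collided. They cannot all collide, since $q_1+q_2-2z$ is a nonzero torsion class. If $q_1$ and $q_2$ collide, $f$ is regular. If $z$ collides with a pole, the torus has orders $(a,-a)$. Since $a<n$, this divisor is contracted, by merging and the minimality of $n$.
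\item On any other vertical divisor all vertices are spheres. Either one of them has four special points, or there are three spheres with three special points each. The divisor is contracted by merging and Proposition \ref{sphereprop} in the first case, and by Lemma \ref{scaling} in the second.
\end{itemize}
Lemma \ref{nef}(3), applied to $f-(-1)^a$, shows that $E\cap\ol Q$ is contracted. This holds for each $\ol Q$, so $(U,P)$ is null by \eqref{enlarge}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twopoles}]
Suppose that $\alpha$ has infinite image. Take the tower $\Gamma$ of Lemma \ref{tower}, and let $P$ be its vertex with a one-dimensional stratum. If $P$ is not the root, then $\alpha(D_\Gamma)$ is finite by merging and Propositions \ref{sphereprop} and \ref{torusprop}. If $P$ is the root, it is a sphere with orders $(0,0,-1,-1)$. Each edge at $P$ then has a unique prong-matching, so each component of $D_\Gamma$ is dominated by $\cM_{0,4}$. Again $\alpha(D_\Gamma)$ is finite. Both conclusions contradict Lemma \ref{tower}.
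\end{proof}

\section{Holomorphic strata}\label{holo}

In this section $\mu$ is a partition of $2g-2$, with $g\geq2$, and $X$ is a component of $\cP(\mu)$. By the residue theorem, the edge of a horizontal divisor is nonseparating. So gluing the two simple poles maps $\cP(\mu,-1,-1)$ onto a dense subset of the horizontal boundary of $\ol\cP(\mu)$.

\subsection{The Albanese variety}
A rational map from a smooth variety to an abelian variety is defined everywhere. Working in \'etale charts gives the same statement for smooth Deligne--Mumford stacks.

\begin{proof}[Proof of Theorem \ref{compact}(1)]
Let $\alpha:\ol\cP(\mu)\to A$ be a morphism with infinite image. Its composition with the gluing map extends to $\ol\cP(\mu,-1,-1)$. By Proposition \ref{twopoles}, the horizontal boundary has finite image.

Among the graphs without horizontal edges for which $\alpha(D_\Gamma)$ is infinite, choose one with the most levels. Then $F=\alpha(D_\Gamma\setminus D_\Gamma^\circ)$ is finite. The vertices on the top level have no poles, so by Lemma \ref{scaling} there is only one of them. Let it have genus $h\geq1$ and $r\geq1$ special points.

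Let $\Theta\subset A$ be a general very ample divisor. It misses $F$, so $Z=p((\alpha c)^{-1}\Theta)$ is a nonempty complete divisor contained in $\prod B_i$. Choose $(b,y)\in Z$, where $b$ lies in a component $S$ of the open top-level stratum. Then $Z\cap(\ol S\times\{y\})$ is a nonempty complete subvariety of $S$ of codimension at most one. Since $S$ embeds in $\cM_{h,r}$, Lemma \ref{diaz} gives
$$2h+r-3\leq h-1.$$
Hence $h=r=1$. So $S=\cM_{1,1}$, and the edge at the top vertex has a unique prong-matching. The set $\Gl(\ol S\times\{y\})$ is then a union of rational curves, each of which meets $D_\Gamma\setminus D_\Gamma^\circ$. Its image lies in $F$, which contradicts $(b,y)\in Z$.

Thus every rational map from $\ol X$ to an abelian variety is constant. A resolution of its coarse space has trivial Albanese variety. The coarse space has quotient singularities, so $H^1(\ol X,\QQ)=0$ and $H^1(\ol X,\cO)=0$.
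\end{proof}

\subsection{Invertible functions}
We test boundary relations on Teichm\"uller curves, as in Chen--M\"oller \cite{CM}. The $\mathrm{GL}_2^+(\RR)$-orbit of a differential whose relative periods lie in $\QQ(\sqrt{-1})$ projects to a noncompact algebraic curve in $X$. Such differentials are dense. The limit at a cusp is obtained by stretching all cylinders in a periodic direction to infinite height, so it has one level and only horizontal edges. The closure of the curve therefore meets the horizontal boundary and meets no vertical divisor.

The next lemma is a consequence of the classification of components; compare \cite{DGL}.

\begin{lemma}\label{irreducible}
The horizontal boundary of $\ol X$ is irreducible.
\end{lemma}

\begin{proof}
The gluing map factors through the quotient of $\cP(\mu,-1,-1)$ by the exchange of the poles. This quotient has the same components as the unlabelled stratum. For nonhyperelliptic components this is part of Theorem \ref{components}. For twin components it holds because the involution exchanges the two zeros, and for a single zero it is clear.

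By Theorem \ref{components}, the number of irreducible horizontal divisors is thus at most the number of components of $\cP(\mu)$. The closure of each component contains at least one, since the component contains a Teichm\"uller curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}(2)]
Let $f$ be an invertible function on $X$, and let $e$ be its order along the horizontal divisor $D$. For the closure $C$ of one of the Teichm\"uller curves above we have
$$0=C\cdot\operatorname{div}(f)=e\,(C\cdot D),\qquad C\cdot D>0.$$
So $e=0$. Then $f$ is regular on $C$, and hence constant on it. By density, the pullback of $f$ to $\cH(\mu)$ is invariant under $\mathrm{GL}_2^+(\RR)$. In period coordinates $w_j$ this gives $\sum\ol w_j\,\partial f/\partial w_j=0$. Differentiating with respect to $\ol w_j$ shows that $f$ is constant.

Since $H^1(\ol X,\cO)=0$, the exponential sequence and GAGA show that $\Pic\ol X$ embeds in $H^2(\ol X,\ZZ)$. So a multiple of any relation among the boundary divisors in $H^2(\ol X,\QQ)$ is the divisor of an invertible function on $X$. Such a relation must be trivial.
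\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D_i$ be the irreducible boundary divisors. Apply Theorem \ref{compact} to the exact sequence
$$H^1(\ol X,\QQ)\to H^1(X,\QQ)\to\bigoplus_i\QQ D_i\to H^2(\ol X,\QQ).\qedhere$$
\end{proof}

\subsection{Picard groups}

\begin{proof}[Proof of Theorem \ref{picard}]
The group $\Pic\ol X$ embeds in $H^2(\ol X,\ZZ)$ and surjects onto $\Pic X$. So $\Pic X$ is finitely generated. All invertible functions on $X$ are constant, so for every $N\geq1$ the Kummer sequence gives
$$(\Pic X)[N]\cong H^1(X,\ZZ/N),\qquad \Pic X/N\hookrightarrow H^2(X,\ZZ/N).$$
The first statement identifies the torsion subgroup. The second shows that an element of the kernel of $c_1$ is divisible by every $N$. In a finitely generated group such an element is zero.
\end{proof}

A component with unlabelled zeros is the stack quotient of some $X$ by a finite group, which also acts on $\ol X$. The vanishing of $H^1$ and the constancy of invertible functions pass to the quotients. So Theorems \ref{main} and \ref{picard} hold for it as well.

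\begin{proof}[Proof of Corollary \ref{unproj}]
The space $\cH$ is the complement of the zero section in $\eta$, so $\Pic\cH=\Pic X/\langle\eta\rangle$. By Theorem \ref{main} and the Gysin sequence, $H^1(\cH,\QQ)$ is the kernel of the map $\QQ\to H^2(X,\QQ)$ sending $1$ to $c_1(\eta)$. By Theorem \ref{picard}, this map is zero exactly when $\eta$ is torsion.
\end{proof}

\subsection{A cover with nontrivial Albanese variety}

\begin{proof}[Proof of Proposition \ref{example}]
On the even component we have $h^0(z_1+z_2+z_3)=2$. Its projectivization has dimension $9$, and the hyperelliptic locus in it has dimension $8$. So a general member has a function $t$ of degree $3$ with poles $z_1,z_2,z_3$, unique up to affine transformations.

Write the prongs as $v_i=r_i\,d(1/t)$. The point $[r_1:r_2:r_3]\in\PP^2$ does not depend on the choice of $t$. If $\omega$ is our differential, then $t^3\omega$ has simple poles at the $z_i$ with residues $r_i^3$, and no other poles. The residue theorem gives
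$$r_1^3+r_2^3+r_3^3=0.$$

To see that this map is nonconstant, take distinct $e_1,e_2,e_3$ and consider the smooth curve
$$G(t,y)=(y-e_1t^2)(y-e_2t^2)(y-e_3t^2)-1=0$$
with $\omega=dt/G_y$. This differential has double zeros at the three points at infinity and no other zeros, and it lies in the even component. For $\{i,j,k\}=\{1,2,3\}$ we find $r_i^3=-1/\big((e_i-e_j)(e_i-e_k)\big)$. The ratios of these numbers vary with the $e_i$.

A smooth projective model of the cover therefore has uncountable $\Pic^0$. Removing finitely many divisors divides the Picard group by a finitely generated subgroup. So a dense open subscheme of the cover has uncountable Picard group, and this group is a quotient of the Picard group of the cover.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Arbarello and M. Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998).

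\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, II}, Springer, 2011.

\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.

\bibitem{Bo1} C. Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem{Bo2} C. Boissy, \emph{Moduli space of meromorphic differentials with marked horizontal separatrices}, Algebr. Geom. Topol. \textbf{20} (2020); arXiv:1507.00555.

\bibitem{CS} A. Calderon and N. Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{Ch1} D. Chen, \emph{Affine geometry of strata of differentials}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem{Ch2} D. Chen, \emph{Nonvarying and varying strata of Abelian differentials}, arXiv:2612.17279.

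\bibitem{CCM} D. Chen, M. Costantini and M. M\"oller, \emph{On the Kodaira dimension of moduli spaces of Abelian differentials}, arXiv:2204.11943.

\bibitem{CL} D. Chen and H. Larson, \emph{Independence of tautological classes and cohomological stability for strata of differentials}, arXiv:2603.23850.

\bibitem{CM} D. Chen and M. M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. \textbf{16} (2012).

\bibitem{CY} D. Chen and F. Yu, \emph{An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem{CMZ} M. Costantini, M. M\"oller and J. Zachhuber, \emph{The Chern classes and the Euler characteristic of the moduli spaces of abelian differentials}, Forum Math. Pi \textbf{10} (2022); arXiv:2006.12803.

\bibitem{DL} P. Devkota and M. Lee, \emph{Cohomology ring of the strata of holomorphic differentials of genus 3}, arXiv:2610.17985.

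\bibitem{Di} S. Diaz, \emph{A bound on the dimensions of complete subvarieties of $\cM_g$}, Duke Math. J. \textbf{51} (1984).

\bibitem{DGL} B. Dozier, S. Grushevsky and M. Lee, \emph{Ends of the strata of differentials}, arXiv:2504.21756.

\bibitem{Gi} R. Giannini, \emph{About the even minimal stratum of translation surfaces in genus 4}, arXiv:2412.13936.

\bibitem{GKM} A. Gibney, S. Keel and I. Morrison, \emph{Towards the ample cone of $\ol M_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{Hain} R. Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in: Current topics in complex algebraic geometry, MSRI Publ. \textbf{28}, 1995.

\bibitem{Harris} J. Harris, \emph{Theta-characteristics on algebraic curves}, Trans. Amer. Math. Soc. \textbf{271} (1982).

\bibitem{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

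\bibitem{Ko} K. Kordek, \emph{Picard groups of moduli spaces of curves with symmetry}, arXiv:1611.07433.

\bibitem{LM} E. Looijenga and G. Mondello, \emph{The fine structure of the moduli space of abelian differentials in genus 3}, Geom. Dedicata \textbf{169} (2014).

\bibitem{Mu} D. Mumford, \emph{Abelian quotients of the Teichm\"uller modular group}, J. Analyse Math. \textbf{18} (1967).

\bibitem{Sal} N. Salter, \emph{Fundamental groups of strata of abelian differentials of low codimension}, arXiv:2509.25357.

\bibitem{Sau} A. Sauvaget, \emph{Cohomology classes of strata of differentials}, Geom. Topol. \textbf{23} (2019).

\bibitem{To} P. Tosteson, \emph{Stable homology of strata of abelian differentials}, arXiv:2603.24563.

\end{thebibliography}

\end{document}
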